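# Distance Oracles for Minor-Free Digraphs via Slabbing of Path Systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give $(1+\varepsilon)$-approximate distance oracles with near-linear space and polylogarithmic query time for *directed* graphs that exclude a fixed minor. For a $K_h$-minor-free digraph with $n$ vertices and edge lengths in $[1..N]$, the oracle consists of one label of $O(h^2\varepsilon^{-1}\log^4 n\log(nN))$ words per vertex. It rests on an elementary separator theorem for arbitrary systems of paths, which, like the tree slabbing of He, Munro, Nekrich, Wild and Wu, cuts at light breadth-first levels. The graph minor structure theorem is not used. The same separator theorem gives polylogarithmic bounds on the directed flow–multicut gap and on the integrality gap of directed Steiner tree in minor-free digraphs.

## 1 Introduction

A table of all distances in a large graph is too big to store, and a fresh search for each query is too slow. *Distance oracles* aim for the size of the graph and the speed of the table. Thorup [20] came within polylogarithmic factors of both goals for planar digraphs, at the price of a $(1+\varepsilon)$-factor in the answers. Abraham and Gavoille [1] extended this in 2006 to *undirected* graphs that exclude a fixed minor.

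The common generalization, to minor-free digraphs, has to our knowledge remained open. The oracles with polylogarithmic query time known for this class are exact, but they use $n^{2-c_h}$ space, where $c_h$ tends to $0$ as $h$ grows [14, 18].

In this paper, we solve the problem. One step of our construction resembles the *tree slabbing* that He et al. [12] introduced for distance oracles in interval graphs. They cut a tree along breadth-first levels that hold only a $1/H$ fraction of the nodes. These *s-nodes* are so few that both sides of a cut can keep a copy, and the parts that remain large are shallow.

We run a breadth-first search in an auxiliary graph in which each edge stands for a whole path of the input. Either that graph has a light level, where we cut, or it is shallow, and a few paths suffice to enlarge a clique minor of the input.

**Our Results on Path Systems.** Take any collection of paths between terminals in a $K_h$-minor-free graph. After setting aside a $1/H$ fraction of the terminals, we split the others into two balanced sides so that $O(h^2H\log n)$ of the paths intersect every path between the sides (Theorem 4). The paths need not be shortest and may overlap arbitrarily.

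**Our Results on Digraphs.** For $K_h$-minor-free digraphs we obtain the following, all in polynomial time.

- **Distances.** Labels of $O(h^2\varepsilon^{-1}\log^4 n\log(nN))$ words give $(1+\varepsilon)$-approximate distances in time linear in the label size (Theorem 7). Given access to the graph, an index of $o(n)$ bits suffices for polylogarithmic query time (Theorem 8).
- **Multicut.** The minimum directed multicut is at most $O(h^2\log^4 n)$ times the maximum multicommodity flow (Theorem 11).
- **Steiner tree.** The flow relaxation of directed Steiner tree with $k$ terminals has integrality gap $O(h^2\log^5 k)$ (Theorem 12).

## 2 Related Work

**Distance Oracles.** Thorup's labels for planar digraphs have $O(\varepsilon^{-1}\log n\log(nN))$ words [20]. Planar reachability is possible in linear space and constant time [13].

For undirected minor-free graphs, the path separators of [1] rely on the Robertson–Seymour structure theorem, whose constants are now known to be polynomials in $h$ of large degree [11]. Linear-space oracles for undirected minor-free graphs were given by Kawarabayashi, Klein and Sommer [15] and, with constant query time, by Chang et al. [6].

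For minor-free digraphs, Bhattacharyya et al. [4] used path separators to build transitive-closure spanners of near-linear size. These capture reachability but not distances. Exact oracles of subquadratic size are due to Le and Wulff-Nilsen [18] for unweighted digraphs and to Karczmarz and Zheng [14] for weighted ones.

**Separators.** Cutting at light breadth-first levels has a long history, including Baker's technique [3]. Growing a clique minor until it separates the graph is due to Alon, Seymour and Thomas [2].

The argument closest to ours is that of Plotkin, Rao and Smith [19], who alternate between these two steps. When every path is a single edge, Theorem 4 is essentially their theorem. What we add is that the search runs in an auxiliary graph while the minor grows in the input, together with a rule for dropping branch sets that keeps the two consistent.

**Multicuts and Steiner Trees.** In general digraphs, the flow–multicut gap is polynomial in $n$ [8], and the integrality gap of directed Steiner tree is $\Omega(\sqrt k)$ [21].

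For planar digraphs, Kawarabayashi and Sidiropoulos [16] proved a polylogarithmic flow–cut gap. Friggstad and Mousavi [10] gave an $O(\log k)$-approximation for planar directed Steiner tree and raised the minor-free case. Chekuri et al. [7] bounded the planar integrality gap by $O(\log^2 k)$. All three results use Thorup's separators. Section 6 follows their outlines with Theorem 4 in that role.

## 3 Notation and Preliminaries

We write $\lg$ for $\log_2$ and $w(A)=\sum_{v\in A}w(v)$. A graph is *$K_h$-minor-free* if it does not contain $h$ nonempty vertex sets that are disjoint, connected and pairwise adjacent. Such sets are called *branch sets*. A digraph is $K_h$-minor-free if its underlying undirected graph is.

A *dipath* is a directed path, and $d(u,v)$ is the length of a shortest dipath from $u$ to $v$, or $\infty$ if there is none. A *$(1+\varepsilon)$-approximate distance* is a value between $d(u,v)$ and $(1+\varepsilon)d(u,v)$. We assume that there are no parallel edges, that $1/\varepsilon$ is an integer, and that a word has $\Theta(\log(nN/\varepsilon))$ bits.

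Two known results are needed, both only in Section 5.2.

**Lemma 1 (Compressed bit vector [5]).** *For any constant $c$, a bit vector of length $n$ with $m$ ones can be stored in $\lg\binom nm+O(n/\log^c n)$ bits with constant-time access and rank.*

**Lemma 2 (Small components [2, 9]).** *Fix $h$. An $n$-vertex $K_h$-minor-free graph has $O(n)$ edges. For any $r\ge1$, one can find in polynomial time $O(n/\sqrt r)$ vertices whose removal leaves components of at most $r$ vertices.*

## 4 Slabbing Path Systems

In this section, $G$ is an undirected $K_h$-minor-free graph. Let $U\subseteq V(G)$ be a nonempty set of *terminals* with weights $w(u)\ge1$, and let $W=w(U)$.

A *path system* $\mathcal P$ is any collection of walks in $G$ with both ends in $U$. A walk may be read from either end. We always include the one-vertex walk at each terminal. A vertex set is *covered* by some walks if it is contained in their union.

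We fix a parameter $H\ge1$ and set $D=\lfloor 2H\lg W\rfloor+1$.

### 4.1 Skinny Levels

**Why are directed separators hard?** Let $\mathcal P$ consist of the dipaths of an oriented $\sqrt n\times\sqrt n$ grid, and call two vertices linked if a dipath joins them.

If all edges point right or down, one dipath is a balanced separator. If all edges point from black to white in a chessboard coloring, no dipath has more than one edge, so a balanced separator needs $\Omega(\sqrt n)$ dipaths. Dipaths alone therefore cannot do the job.

In the second example, however, a breadth-first search along links has many small levels. As in [12], we treat the deep case and the shallow case by different means.

**Lemma 3 (Skinny or shallow).** *Let $\Gamma$ be a graph on a set $Y\subseteq U$, and let $y_0\in Y$. At least one of the following holds.*

1. *Every vertex of $\Gamma$ is within distance $D$ of $y_0$.*
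2. *There is a partition $Y=A\sqcup S'\sqcup A'$ with $A$ and $A'$ nonempty, no edge between $A$ and $A'$, $w(A)\le w(A')$, and $w(S')\le w(A)/H$.*

*Proof.* If $\Gamma$ is disconnected, (2) holds with $S'=\emptyset$. Otherwise let $L_0,\dots,L_\ell$ be the breadth-first levels from $y_0$. For $0<i<\ell$, call $L_i$ *skinny* if
$$w(L_i)\le \min\{w(L_{<i}),\,w(L_{>i})\}/H .$$
A skinny level gives (2), with $S'=L_i$ and $A$ the lighter side.

If $L_i$ is not skinny, then $w(L_{\le i})>(1+1/H)\,w(L_{<i})$ or $w(L_{\ge i})>(1+1/H)\,w(L_{>i})$. These weights lie in $[1,W]$, and $(1+1/H)^H\ge2$. So each alternative holds for at most $H\lg W$ indices. If no level is skinny, then $\ell-1\le 2H\lg W$, which gives (1). ∎

### 4.2 Cutting, Dropping and Growing

**Theorem 4 (Path Slabbing).** *There are a set $Z\subseteq V(G)$ and a partition $U\setminus Z=X\sqcup S\sqcup Y$ with the following properties.*

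1. *$Z$ is covered by at most $2h^2(H\lg W+1)$ walks of $\mathcal P$.*
2. *$w(X)\le\frac23W$ and $w(Y)\le\frac23W$.*
3. *$w(S)\le W/H$.*
4. *Every walk of $\mathcal P$ with one end in $X$ and the other in $Y$ meets $Z$.*

*If $\mathcal P$ is given explicitly, the sets and the covering walks can be found in polynomial time.*

Following [12], we call the elements of $S$ *s-nodes*.

*Proof.* If some terminal $u$ has weight above $\frac23W$, take $Z=\{u\}$, $Y=U\setminus\{u\}$ and $X=S=\emptyset$. Assume from now on that there is no such terminal.

We maintain a partition $U=X\sqcup S\sqcup Y$ and a list $Z_1,\dots,Z_t$ of subsets of $V(G)$, whose union we call $Z$. Initially $Y=U$ and $t=0$. There are three invariants.

- **(I1)** The sets $Z_i$ are nonempty, disjoint, connected and pairwise adjacent in $G$. Each is covered by at most $h(D+1)$ walks of $\mathcal P$.
- **(I2)** Every walk of $\mathcal P$ between $Y$ and $X$ meets $Z$.
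- **(I3)** $w(S)\le w(X)/H$.

Since $G$ is $K_h$-minor-free, (I1) implies $t\le h-1$.

The *link graph* $\Gamma$ has vertex set $Y$. Two terminals are adjacent in $\Gamma$ if some walk of $\mathcal P$ joins them and avoids $Z$. We call $Z_i$ *visible* if some walk of $\mathcal P$, read from an end in $Y$, meets $Z$ for the first time in $Z_i$.

While $w(Y)>\frac23W$, which implies $|Y|\ge2$, we pick any $y_0\in Y$ and apply the first of the following rules that is applicable.

**Cut.** If the search in Lemma 3 finds a partition $A\sqcup S'\sqcup A'$ of $\Gamma$, move $A$ to $X$ and $S'$ to $S$, leaving $Y=A'$.

There is no edge of $\Gamma$ between $A'$ and $A$, so every walk between these sets meets $Z$. This preserves (I2). The bound $w(S')\le w(A)/H$ preserves (I3).

**Drop.** If some $Z_i$ is not visible, remove it from the list.

Consider a walk from $Y$ to $X$. It met $Z$ before the removal, and its first vertex in $Z$ lay in a visible set. That set is still in the list, so (I2) is preserved.

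**Grow.** Otherwise, every vertex of $\Gamma$ is within distance $D$ of $y_0$, and every $Z_i$ is visible. A terminal in $Y\cap Z$ would be isolated in $\Gamma$, so $Y\cap Z=\emptyset$.

For each $i$, choose a walk that starts at some $y_i\in Y$ and first meets $Z$ in $Z_i$. Let $R_i$ be the part of this walk strictly before its first vertex in $Z$. Then $R_i$ contains $y_i$, avoids $Z$, and ends at a neighbor of $Z_i$.

Also choose a path of at most $D$ edges from $y_0$ to $y_i$ in $\Gamma$, and replace each of its edges by a corresponding walk that avoids $Z$. Let $Z_{t+1}$ consist of $y_0$, the vertices of all these walks, and the vertices of all $R_i$.

The set $Z_{t+1}$ is connected, disjoint from $Z$, and adjacent to every $Z_i$. It is covered by at most $1+t(D+1)\le h(D+1)$ walks. Appending it to the list preserves (I1), and enlarging $Z$ preserves (I2).

*Termination.* After a Grow step, $y_0$ is isolated in $\Gamma$, so the next step is a Cut. Every Cut shrinks $Y$, and there are no more Drop steps than Grow steps. The process therefore stops within $3|U|$ steps.

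*The final state.* The last step is a Cut, after which $w(Y)\le\frac23W$. Let $Y'$ be the set $Y$ just before it. Since $w(Y')>\frac23W$,
$$w(X)\le \bigl(W-w(Y')\bigr)+\tfrac12w(Y')<\tfrac23W .$$
Properties (3) and (4) follow from (I3) and (I2). By (I1), $Z$ is covered by at most $h^2(D+1)\le2h^2(H\lg W+1)$ walks. Removing the terminals that lie in $Z$ from $X$, $S$ and $Y$ completes the proof. ∎

The algorithm consults $\mathcal P$ only to find edges of $\Gamma$ and witnesses of visibility. It therefore also runs in polynomial time on an implicit system for which these two tasks are polynomial.

### 4.3 Covering by Hubs

Applying Theorem 4 recursively gives each vertex a short list of paths, which we call its *hubs*.

**Theorem 5 (Hub paths).** *Let $G$ have $n$ vertices, and let $\mathcal P$ be a set of at most $n^2$ paths, each with distinct ends. In polynomial time, we can give every vertex $v$ a list $\Lambda(v)$ of $O(h^2\log^4n)$ paths, each a member of $\mathcal P$ or a single vertex, such that every path of $\mathcal P$ with ends $u,v$ intersects a path in $\Lambda(u)\cap\Lambda(v)$.*

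*Proof.* Call a path *served* once the conclusion holds for it. We work in rounds, with $L=\lfloor\log_{3/2}(2n^2)\rfloor+1$ and $H=4L$.

Suppose $m\ge1$ paths are unserved at the start of a round. Let $w(v)$ be the number of them that have $v$ as an end. The vertices of positive weight form the initial terminal set, of total weight $2m\le2n^2$.

For a nonempty terminal set $U$, apply Theorem 4 to those of the $m$ paths that have both ends in $U$. Add the paths covering $Z$ to $\Lambda(v)$ for every $v\in U$. Then recurse on $X$ and on $Y$.

Weights shrink by a factor of at least $3/2$ in each step, so the recursion has at most $L$ levels. The sets on one level are disjoint. Hence all s-nodes of the round weigh at most $L\cdot2m/H=m/2$ together, and at most $m/2$ of the paths have an s-node as an end.

For any other path, consider the deepest set $U$ that contains both of its ends. Either one end lies in $Z$, or one end lies in $X$ and the other in $Y$. In both cases the path meets $Z$, so it is served.

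Thus $O(\log n)$ rounds suffice. In each round, a vertex lies in at most $L$ sets and receives $O(h^2H\log n)$ hubs from each. ∎

## 5 Distance Oracles

### 5.1 Distances in Minor-Free Digraphs

Let $G$ be a $K_h$-minor-free digraph with integer edge lengths in $[1..N]$. We treat each *scale* $\alpha=1,2,4,\dots,2^{\lceil\lg(nN)\rceil}$ separately.

Let $\mathcal P_\alpha$ contain one shortest dipath for every ordered pair $(u,v)$ with $\alpha/2<d(u,v)\le\alpha$. We apply Theorem 5 to $\mathcal P_\alpha$ in the underlying undirected graph. Although that theorem ignores directions, it takes its hubs from the given system. Every hub is therefore a dipath of length at most $\alpha$.

It remains to encode distances through a hub, for which we use a variant of Thorup's connections [20]. Let $Q=q_1,\dots,q_m$ be a hub, let $p_i$ be the length of $Q$ from $q_1$ to $q_i$, and let $\eta=\varepsilon\alpha/4$. For a vertex $v$, define
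$$
\begin{aligned}
a_j(v)&=\min\{\,i: d(v,q_i)-p_i\le j\eta\,\} &&\text{for } j\in[-4/\varepsilon\,..\,4/\varepsilon],\\
b_k(v)&=\max\{\,i: d(q_i,v)+p_i\le k\eta\,\} &&\text{for } k\in[0\,..\,8/\varepsilon],
\end{aligned}
$$
where $\min\emptyset=\infty$ and $\max\emptyset=-\infty$.

**Lemma 6 (Distances through a hub).**

1. *If $a_j(u)\le b_k(v)$, then $d(u,v)\le(j+k)\eta$.*
2. *If $d(u,v)\le\alpha$ and some shortest dipath from $u$ to $v$ meets $Q$, then there are $j,k$ with $a_j(u)\le b_k(v)$ and $(j+k)\eta\le d(u,v)+2\eta$.*

*Proof.* For (1), let $a=a_j(u)$ and $b=b_k(v)$. Since $a\le b$, we can follow $Q$ from $q_a$ to $q_b$, so
$$d(u,v)\le d(u,q_a)+(p_b-p_a)+d(q_b,v)\le(j+k)\eta .$$

For (2), let $q_i$ lie on the shortest dipath, and set
$$j=\left\lceil\frac{d(u,q_i)-p_i}{\eta}\right\rceil,\qquad k=\left\lceil\frac{d(q_i,v)+p_i}{\eta}\right\rceil .$$
Both are in range, because $d(u,q_i)$, $d(q_i,v)$ and $p_i$ lie in $[0,\alpha]$. By definition, $a_j(u)\le i\le b_k(v)$. Finally, $(j+k)\eta\le d(u,q_i)+d(q_i,v)+2\eta=d(u,v)+2\eta$. ∎

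**Labels.** The label of $v$ starts with the name of $v$. For each scale, it lists the hubs of $v$, identified and sorted by their first and last vertices. With each hub it stores all $a_j(v)$ and $b_k(v)$, which are $O(1/\varepsilon)$ numbers of $O(\log n)$ bits.

**Queries.** If $u=v$, return $0$. Otherwise, merge the hub lists of $u$ and $v$ at each scale. Return the least value $(j+k)\eta$ with $a_j(u)\le b_k(v)$, taken over all scales and common hubs, or $\infty$ if there is none. Since $a_j$ is nonincreasing in $j$ and $b_k$ is nondecreasing in $k$, one scan handles a hub in $O(1/\varepsilon)$ time.

By Lemma 6(1), the answer is at least $d(u,v)$. If $d(u,v)$ is finite, consider the scale with $\alpha/2<d(u,v)\le\alpha$. By Theorem 5, the chosen shortest dipath meets a common hub. By Lemma 6(2), the answer is at most $d(u,v)+\varepsilon\alpha/2\le(1+\varepsilon)d(u,v)$.

This proves our main result.

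**Theorem 7 (Minor-free digraphs with distance).** *Let $G$ be an $n$-vertex $K_h$-minor-free digraph with edge lengths in $[1..N]$. In polynomial time, we can assign each vertex a label of*
$$O(h^2\varepsilon^{-1}\log^4n\,\log(nN))$$
*words, such that a $(1+\varepsilon)$-approximate distance from $u$ to $v$ can be computed from the labels of $u$ and $v$ in time linear in their size. The hidden constants are absolute.*

### 5.2 An Index of Sublinear Size

If the graph is stored anyway, only a few vertices need labels. This is the approach of [15] for undirected graphs. Fix $h$, $\varepsilon$ and $c\ge1$, and let $N\le n^{O(1)}$, so that a label has $O(\log^6n)$ bits.

Let $r=\lceil\lg^{2c+12}n\rceil$. Let $R$ consist of the set from Lemma 2 and all vertices of degree above $r$. Then $|R|=O(n/\log^{c+6}n)$. We store the characteristic vector of $R$ using Lemma 1, and the labels of the vertices in $R$ in an array indexed by rank. This takes $O(n/\log^cn)$ bits.

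To answer a query, run Dijkstra's algorithm forward from $u$ and backward from $v$, never scanning the edges of a vertex in $R$. Each search sees $O(r^2)$ vertices and edges. Write $d'$ for the distances found.

Return the minimum of $d'(u,v)$ and all values $d'(u,a)+\tilde d(a,b)+d'(b,v)$. Here $a,b\in R$ range over the vertices reached by the two searches, and $\tilde d$ is the estimate from the labels.

Every candidate is at least $d(u,v)$. A shortest dipath that avoids $R$ is found exactly. Otherwise, its first and last vertices in $R$ give a candidate of at most $(1+\varepsilon)d(u,v)$.

**Theorem 8 (Succinct distance index).** *Fix $h$, $\varepsilon$ and $c\ge 1$. A $K_h$-minor-free digraph with polynomially bounded positive integer lengths has an index of $O(n/\log^cn)$ bits that gives $(1+\varepsilon)$-approximate distances in polylogarithmic time, given access to the incoming and outgoing edges of each vertex.*

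The index works with any numbering of the vertices by $1,\dots,n$. It can thus be added to any succinct representation that lists incident edges, at a cost of $o(n)$ bits.

### 5.3 Distances in Undirected Graphs

In undirected graphs, scales are unnecessary because of the following fact [17, 20]. For a shortest path $Q$ and a vertex $v$ in the same component, one can find $O(1/\varepsilon)$ *portals* on $Q$ such that every $x\in Q$ has a portal $p$ with $d(v,p)+d(p,x)\le(1+\varepsilon)d(v,x)$.

We apply Theorem 5 once, with one shortest path per connected pair. For each hub, a vertex stores its distances to its portals and their positions along the hub. A query minimizes $d(u,p)+d(p,p')+d(p',v)$ over common hubs, portals $p$ of $u$, and portals $p'$ of $v$. The chosen shortest path meets a common hub at some vertex $x$, and the two portals for $x$ give a value of at most $(1+\varepsilon)d(u,v)$.

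**Theorem 9 (Undirected minor-free graphs with distance).** *Undirected $K_h$-minor-free graphs have $(1+\varepsilon)$-approximate distance labels of $O(h^2\varepsilon^{-1}\log^4n)$ words.*

Compared with [1], this costs more logarithmic factors, but it replaces the constant from the structure theorem by $h^2$.

## 6 Multicuts and Steiner Trees

In this section, $G$ is a $K_h$-minor-free digraph with edge costs $c_e>0$.

### 6.1 Directed Multicut

Given pairs $(s_i,t_i)$ of distinct vertices, a *multicut* is an edge set that meets every dipath from $s_i$ to $t_i$, for all $i$. The standard relaxation chooses lengths $x_e\ge0$ with $d(s_i,t_i)\ge1$ for all $i$, and minimizes $F=\sum_ec_ex_e$. By duality, $F$ is the maximum multicommodity flow under capacities $c$. We fix optimal lengths and assume $F>0$, since otherwise there is nothing to cut.

We first deal with all dipaths that cross one short dipath.

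**Lemma 10 (Guarding a dipath).** *Let $Q$ be a dipath of length at most $1/8$. We can delete a random edge set, containing each edge $e$ with probability $O(x_e\log n)$, so that whenever a surviving dipath from $u$ to $v$ meets $Q$, the original distance satisfies $d(u,v)\le3/4$.*

*Proof.* Let $Q=q_1,\dots,q_m$ and $f_j(u)=\min_{i\le j}d(u,q_i)$. Choose independent uniform thresholds $\rho_1,\dots,\rho_m\in[0,1/4]$.

For each vertex $u$, run a binary search that starts with $[a,b]=[1,m+1]$. While $a<b$, let $j=\lfloor(a+b)/2\rfloor$. If $f_j(u)\le\rho_j$, set $b=j$; otherwise set $a=j+1$. Let $\iota(u)$ be the final value. If $\iota(u)\le m$, then $f_{\iota(u)}(u)\le1/4$. Also $\iota(q_i)\le i$, because $q_i$ passes every test with $j\ge i$.

Delete each edge $e=(u,u')$ with $\iota(u)>\iota(u')$. For such an edge, the first test on which the two searches differ has
$$f_j(u')\le\rho_j<f_j(u)\le f_j(u')+x_e .$$
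Each test in a search uses a fresh threshold. Conditioned on the earlier tests, this event thus has probability at most $4x_e$, and there are $O(\log n)$ tests.

Along a surviving dipath, $\iota$ never decreases. So if $u$ still reaches $q_i$, then $\iota(u)\le i$, and $d(u,q_i)\le\frac14+\frac18$. The same construction in the reversed digraph ensures $d(q_i,v)\le\frac38$ whenever $q_i$ still reaches $v$. ∎

Give each vertex the weight $w(v)=1+\frac nF\sum_{e\text{ leaving }v}c_ex_e$, so that the total weight is $2n$. Let $L=\lfloor\log_{4/3}(2n)\rfloor+1$ and $H=12L$. Starting with $U=V(G)$, we process each nonempty set $U$ as follows.

1. Apply Theorem 4 to $G[U]$, with terminal set $U$ and all dipaths of length at most $1/8$. This system is closed under subpaths, so shortest-path computations find the links and the witnesses of visibility.
2. Apply Lemma 10 in $G[U]$ to each dipath covering $Z$.
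3. Pick $\rho\in[0,1/8]$ uniformly. In $G[U\setminus Z]$, delete the edges that leave the set of vertices at distance at most $\rho$ from $X$. Do the same for $Y$.
4. Recurse on $X\cup S$ and on $Y\cup S$. As in tree slabbing, the s-nodes belong to both sides.

**Correctness.** We show by induction that every surviving dipath inside $U$, say from $u$ to $v$, has $d(u,v)<1$ in $G$. If the dipath meets $Z$, this follows from Step 2.

Otherwise it lies in $G[U\setminus Z]$. By Theorem 4(4), the set grown from $X$ in Step 3 contains no vertex of $Y$, and vice versa. So the dipath cannot visit both $X$ and $Y$. It therefore lies in $X\cup S$ or in $Y\cup S$, and induction applies. In particular, no dipath from $s_i$ to $t_i$ survives.

**Cost.** Each child of $U$ weighs at most $(\frac23+\frac1H)w(U)\le\frac34w(U)$, so there are at most $L$ levels. The two children together weigh at most $(1+\frac1H)w(U)$. Each level thus has total weight at most $2n(1+\frac1H)^L\le3n$, which also bounds its number of sets.

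Processing $U$ guards $O(h^2\log^2n)$ dipaths, and Step 3 deletes an edge $e$ with probability at most $16x_e$. The expected cost at $U$ is therefore
$$O(h^2\log^3n)\sum_{e\in G[U]}c_ex_e\;\le\; O(h^2\log^3n)\cdot w(U)\,F/n .$$
Summing over the levels gives the following.

**Theorem 11 (Directed multicut).** *In a $K_h$-minor-free digraph, a multicut of expected cost $O(h^2\log^4n)$ times the maximum multicommodity flow can be found in randomized polynomial time.*

### 6.2 Directed Steiner Tree

Given a root and $k\ge2$ terminals, we must buy edges so that the root reaches every terminal. The flow relaxation minimizes $F=\sum_ec_ex_e$ over capacities $x$ that admit, for each terminal separately, a unit flow from the root.

Fix an optimal solution. Decompose the flow to each terminal into polynomially many dipaths, with *masses* that sum to $1$. For each terminal, the mass of its dipaths through an edge $e$ is at most $x_e$.

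We work in rounds, with unit weights, $L=\lfloor\log_{3/2}k\rfloor+1$ and $H=2L$. A round is a recursion on sets $U$ of terminals. Each terminal in $U$ owns some *tails*. These are suffixes of its flow paths that start at vertices already reachable from the root by bought edges. Initially, $U$ is the set of unconnected terminals and the tails are the entire flow paths.

Let $F_U$ be the sum of $c_ex_e$ over all edges that lie on a tail of a terminal in $U$. We process each nonempty set $U$ as follows.

1. Discard all tails that cost more than $2L\,F_U$.
2. For any two remaining tails, possibly equal, and any common vertex $s$, form the walk that goes backward along the first tail from its terminal to $s$, and then forward along the second tail to its terminal. Apply Theorem 4 to these walks.
3. For each walk covering $Z$, buy both of its tails. The root now reaches all of $Z$.
4. Shorten each tail that meets $Z$ so that it starts at its last vertex in $Z$. Recurse on $X$ and on $Y$.

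**Correctness.** The recursion has at most $L$ levels. For each terminal, the sum of mass times cost over its tails is at most $F_U$. By Markov's inequality, Step 1 discards at most $1/(2L)$ of its mass. Every terminal thus keeps mass at least $1/2$. In particular it keeps a tail, so the system in Step 2 contains its one-vertex walk.

Each terminal of the round ends up either in some set $Z$, where it is connected, or as an s-node. The s-nodes make up at most a fraction $L/H=1/2$ of these terminals. Hence $\lfloor\lg k\rfloor+1$ rounds connect all terminals.

**Cost.** After Step 4, the tails of $X$ are edge-disjoint from those of $Y$. Indeed, suppose two of them shared an edge with head $s$. Both avoid $Z$ from $s$ onward. They would then form a walk between $X$ and $Y$ that avoids $Z$, contradicting Theorem 4(4).

It follows that $F_X+F_Y\le F_U$, so the values $F_U$ on one level sum to at most $F$. At $U$ we buy $O(h^2\log^2k)$ tails, each of cost at most $2L\,F_U$. One level therefore costs $O(h^2\log^3k)\,F$. Summing over levels and rounds gives our last result.

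**Theorem 12 (Directed Steiner tree).** *In a $K_h$-minor-free digraph with $k$ terminals, a directed Steiner tree of cost $O(h^2\log^5k)$ times the value of the flow relaxation can be found in deterministic polynomial time.*

## 7 Conclusion

We have given approximate distance oracles of near-linear size for minor-free digraphs, and polylogarithmic integrality gaps for two directed optimization problems. All of them come from one dichotomy: the link graph of a path system either has a light breadth-first level, or it is shallow enough to supply the next branch set of a clique minor.

We do not claim that the bounds are tight. For planar digraphs, Thorup's labels are smaller than ours by a factor of $\log^3n$. Every digraph on $h-1$ vertices is $K_h$-minor-free, so labels need $\Omega(h)$ bits, whereas our dependence on $h$ is quadratic. Closing these two gaps, and constructing the oracle in near-linear time, remain open.

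## References

1. I. Abraham and C. Gavoille. Object location using path separators. *PODC*, 2006.
2. N. Alon, P. Seymour and R. Thomas. A separator theorem for nonplanar graphs. *J. Amer. Math. Soc.*, 1990.
3. B. S. Baker. Approximation algorithms for NP-complete problems on planar graphs. *J. ACM*, 1994.
4. A. Bhattacharyya, E. Grigorescu, K. Jung, S. Raskhodnikova and D. P. Woodruff. Transitive-closure spanners. *SIAM J. Comput.*, 2012.
5. M. Pătraşcu. Succincter. *FOCS*, 2008.
6. H.-C. Chang, J. Conroy, H. Le, L. Milenković, S. Solomon and C. Than. Shortcut partitions in minor-free graphs: Steiner point removal, distance oracles, tree covers, and more. *SODA*, 2024.
7. C. Chekuri, R. Jain, S. Kulkarni, D. W. Zheng and W. Zhu. From directed Steiner tree to directed polymatroid Steiner tree in planar graphs. *ESA*, 2024.
8. J. Chuzhoy and S. Khanna. Polynomial flow-cut gaps and hardness of directed cut problems. *J. ACM*, 2009.
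9. R. J. Lipton and R. E. Tarjan. Applications of a planar separator theorem. *SIAM J. Comput.*, 1980.
10. Z. Friggstad and R. Mousavi. An $O(\log k)$-approximation for directed Steiner tree in planar graphs. *ICALP*, 2023.
11. M. Gorsky, M. T. Seweryn and S. Wiederrecht. Polynomial bounds for the graph minor structure theorem. *FOCS*, 2025.
12. M. He, J. I. Munro, Y. Nekrich, S. Wild and K. Wu. Distance oracles for interval graphs via breadth-first rank/select in succinct trees. *ISAAC*, 2020. arXiv:2005.07644.
13. J. Holm, E. Rotenberg and M. Thorup. Planar reachability in linear space and constant time. *FOCS*, 2015. arXiv:1411.5867.
14. A. Karczmarz and D. W. Zheng. Subquadratic algorithms in minor-free digraphs: (weighted) distance oracles, decremental reachability, and more. *SODA*, 2025.
15. K. Kawarabayashi, P. N. Klein and C. Sommer. Linear-space approximate distance oracles for planar, bounded-genus and minor-free graphs. *ICALP*, 2011.
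16. K. Kawarabayashi and A. Sidiropoulos. Embeddings of planar quasimetrics into directed $\ell_1$ and polylogarithmic approximation for directed sparsest-cut. *FOCS*, 2021.
17. P. N. Klein. Preprocessing an undirected planar network to enable fast approximate distance queries. *SODA*, 2002.
18. H. Le and C. Wulff-Nilsen. VC set systems in minor-free (di)graphs and applications. *SODA*, 2024.
19. S. Plotkin, S. Rao and W. D. Smith. Shallow excluded minors and improved graph decompositions. *SODA*, 1994.
20. M. Thorup. Compact oracles for reachability and approximate distances in planar digraphs. *J. ACM*, 2004.
21. L. Zosin and S. Khuller. On directed Steiner trees. *SODA*, 2002.
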